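\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{defn}{Definition}
\newtheorem{applemma}{Lemma}
\renewcommand{\theapplemma}{A.\arabic{applemma}}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{The Michael--Simon inequality under bounded Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the $L^1$ Michael--Simon inequality for hypersurfaces of a
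non-collapsed manifold with bounded Ricci curvature. No bound on the sectional
curvature or on the injectivity radius is assumed. In a Ricci-flat manifold with
Euclidean volume growth the inequality has no lower order term, and its constant
depends only on the dimension and the asymptotic volume ratio. The corresponding
statement is false in higher codimension. The main step is to show that the
singular set of a non-collapsed Ricci-flat limit space has zero capacity on
every stationary varifold of codimension one. We also treat manifolds with
non-negative Ricci curvature whose scalar curvature decays quadratically.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $(N,g)$ be a complete, connected Riemannian manifold of dimension
$n=m+1\geq4$, and let $\Sigma$ be an immersed hypersurface in $N$, possibly with
boundary, with mean curvature $H$. If $N=\R^n$, the inequality of Allard
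\cite{allard} and Michael and Simon \cite{ms} states that
\begin{equation}\label{MS}
 \left(\int_\Sigma|f|^{\frac m{m-1}}\right)^{\frac{m-1}m}\leq
 C\left(\int_\Sigma\big(|\nabla f|+|H||f|\big)+\int_{\partial\Sigma}|f|\right)
 \quad\text{for }f\in C^\infty_c(\Sigma),
\end{equation}
with $C$ independent of $\Sigma$. It contains the isoperimetric inequality for
minimal hypersurfaces and implies the analogous $L^p$ inequalities for $1<p<m$.

The Sobolev constant of $N$ itself is controlled by Ricci curvature and volume.
The problem we study is whether these quantities also control the constant in
\eqref{MS}. The known Riemannian versions of \eqref{MS} require more. Hoffman and
Spruck \cite{hs} assume an upper bound on the sectional curvature and a lower
bound on the injectivity radius. Brendle \cite{brendle} assumes non-negative
sectional curvature and Euclidean volume growth. His volume assumption is relaxed
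in \cite{irv}, and his curvature assumption is relaxed to non-negative
intermediate Ricci curvature in \cite{mawu,klr}. A Ricci-flat manifold satisfying
one of these sign conditions is flat.

Under a lower Ricci bound, $L^1$ inequalities are known for special
hypersurfaces: for minimal graphs over non-collapsed manifolds \cite{ding}, and,
with $f=1$, for outward minimizing boundaries \cite{bfm}. The closest result for
general hypersurfaces is due to Deng \cite{deng}. He proves the $L^2$ version of
\eqref{MS} for closed hypersurfaces when $\Ric\geq0$ and $N$ has Euclidean volume
growth. That version does not yield the isoperimetric inequality. Here we solve
the $L^1$ problem for two-sided Ricci bounds.

We fix $\theta\in\,]0,\omega_n[$, where $\omega_k$ is the volume of the unit ball
of $\R^k$. Except in section \ref{sec-nonneg} and Lemma \ref{smoothing}, the
letters $c$ and $C$ denote positive constants depending only on $n$ and $\theta$.
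The geometry of $N$ will enter through two length scales.

\begin{defn}\label{defscales}
The \emph{Ricci scale} $R(x)$ at $x\in N$ is the supremum of those $r>0$ for which
\[
 |\Ric|\leq r^{-2}\text{ in }B_r(x),\qquad
 \Vol B_s(y)\geq\theta s^n\text{ whenever }\dist(x,y)+s\leq r.
\]
The \emph{harmonic scale} $\rho(x)$ is the supremum of those $r\leq R(x)$ for
which $B_r(x)$ carries harmonic coordinates with
$\frac12(\delta_{ij})\leq(g_{ij})\leq2(\delta_{ij})$ and
$r|\partial_kg_{ij}|\leq1$.
\end{defn}

\begin{remark}
Each of the functions $R$ and $\rho$ is positive, and is either $1$-Lipschitz or
identically infinite. The ratio $\rho/R$ can be arbitrarily small, but only on a
small set. Cheeger and Naber \cite[Section 1]{cn} prove that if $|\Ric|\leq n-1$
in $B_2(x)$ and $\Vol B_1(x)\geq v$, then the points of $B_1(x)$ with harmonic
radius at most $r$ fill a volume at most $C(n,v,q)r^q$, for every $q<4$. We take
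$q=\frac{15}4$ and rescale:
\begin{equation}\label{CN}
 \Vol\big(\{\rho<r\}\cap B_s(x)\big)\leq C\left(\frac rs\right)^{\frac{15}4}s^n
 \qquad\text{for }r>0,\quad 0<s\leq\tfrac14R(x).
\end{equation}
\end{remark}

By a \emph{varifold} we always mean a Radon measure $V$ on the bundle of tangent
hyperplanes $P$. Its weight $\mu$ is its projection to the base. We write
$\dv_PX$ and $\Delta_P\varphi$ for the traces of $\nabla X$ and $\nabla^2\varphi$
over $P$. The first variation of $V$ is $\delta V(X)=\int\dv_PX\dd V$, for
smooth, compactly supported vector fields $X$, and $\|\delta V\|$ is its total
variation. If $\delta V=0$, then $V$ is called stationary.

\begin{thm}\label{thmmain}
Every compactly supported rectifiable varifold in $N$ whose density is at least
$1$ $\mu$-a.\,e.\;satisfies
\begin{equation}\label{isop}
 \mu(N)^{\frac{m-1}m}\leq C\left(\|\delta V\|(N)+\int_N\frac{\dd\mu}R\right).
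\end{equation}
For every immersed hypersurface $\Sigma$ and every $f\in C_c^\infty(\Sigma)$,
\begin{equation}\label{sob}
 \left(\int_\Sigma|f|^{\frac m{m-1}}\right)^{\frac{m-1}m}\leq
 C\left(\int_\Sigma\Big(|\nabla f|+|H||f|+\frac{|f|}R\Big)
 +\int_{\partial\Sigma}|f|\right).
\end{equation}
In particular, if $\Ric=0$ and $\lim_{r\to\infty}r^{-n}\Vol B_r\geq\theta$, then
\eqref{MS} holds with $C=C(n,\theta)$.
\end{thm}

If $|\Ric|\leq1$ and all unit balls have volume at least $v$, then $R\geq1$ for a
suitable $\theta=\theta(n,v)$. By H\"older's inequality, \eqref{MS} then holds
with $C=C(n,v)$ as soon as the area of $\supp f$ is at most $c(n,v)$. This is the
theorem of Hoffman and Spruck for hypersurfaces, with Ricci curvature and volume
in place of sectional curvature and injectivity radius. It applies uniformly to
non-collapsed Einstein manifolds that degenerate to a singular space.

Codimension one is essential. The Eguchi--Hanson space \cite{eh} contains a
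totally geodesic $2$-sphere. Its product with $\R^{n-4}$ is Ricci-flat, has
Euclidean volume growth, and contains the minimal submanifolds
$S^2\times\R^{k-2}$, $2\leq k\leq n-2$. None of them satisfies the
$k$-dimensional isoperimetric inequality. The volume assumption cannot be dropped
either, as the slices of a flat cylinder $T^m\times\R$ show.

Below the harmonic scale the Euclidean proof of \eqref{MS} works. Localizing to
that scale produces an error $\int\rho^{-1}\dd\mu$, which we control by the
following Hardy inequality.

\begin{thm}\label{thmhardy}
Every compactly supported varifold in $N$ satisfies
\[
 \int_N\frac{\dd\mu}\rho\leq C\left(\|\delta V\|(N)+\int_N\frac{\dd\mu}R\right).
\]
\end{thm}

Theorem \ref{thmhardy} is deduced by compactness from a removable singularity
theorem on the following spaces.

\begin{defn}\label{deflimit}
A \emph{limit space} is a pointed Gromov--Hausdorff limit $Y$ of $n$-manifolds
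$(N_j,p_j)$ such that $R(p_j)\to\infty$ and the harmonic scales converge locally
uniformly to a function $\rho\colon Y\to[0,\infty[$. We regard $\rho$ as a part
of the data and call $S=\{\rho=0\}$ the \emph{singular set}.
\end{defn}

The set $Y\setminus S$ is a smooth Ricci-flat manifold, see section
\ref{sec-limit}.

\begin{thm}\label{thmremove}
Let $Y$ be a limit space, $x\in Y$, and let $V$ be a stationary varifold of
finite mass in $B_3(x)\setminus S$. Then, with $C_0=C_0(n,\theta)$,
\[
 \mu\big(\{\rho<r\}\cap B_1(x)\big)\leq C_0\,r^{\frac74}\,\mu(B_2(x))
 \qquad\text{for all }r>0.
\]
\end{thm}

Apart from finiteness of mass, nothing is assumed about $V$ near $S$. This is
what allows us to reach the exponent $1$: the mass at a given value of $\rho$ is
estimated using the first variation only at comparable values of $\rho$, and such
estimates can be summed over all scales.

Our last result concerns manifolds that need not be Einstein.

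\begin{thm}\label{thmnonneg}
Suppose that $N$ has $\Ric\geq0$ and Euclidean volume growth, and that its scalar
curvature is $O(\dist(\cdot,o)^{-2})$ at infinity for some $o\in N$. Then
\eqref{MS} holds for all immersed hypersurfaces, with $C$ depending only on $N$.
\end{thm}

We do not know whether the decay assumption can be removed. Thus the $L^1$
problem under a lower Ricci bound alone is not settled here. Our constants come
from compactness arguments and are not explicit.

One step of the proof resembles the method by which Giacomelli, {\L}asica and
Moll \cite{glm} obtain Lipschitz bounds for the $1$-harmonic flow. They smooth
the problem and integrate Bochner's identity against a weight. The resulting
bounds do not depend on the smoothing and see only the Ricci tensor of the
domain, while the term carried by the boundary has a sign by convexity. We apply
Bochner's identity to the potential generated by a smoothed hypersurface. Convexity is
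not needed, because the second fundamental forms seen from the two sides cancel,
as in the eigenvalue estimate of Choi and Wang \cite{cw}. The outcome is an
estimate of $L^2$ type, like those of \cite{deng}. It proves Theorem
\ref{thmremove} wherever $S$ is known to have zero capacity on $V$.

The main new step is to show that this is always the case. For it we use sums of
functions $\dist(\cdot,y)^{-a}$ with $y\in S$. On a cone with vertex $y$ such a
function is superharmonic along every hyperplane if $a<n-3$, and the sums
converge away from $S$ if $a>\dim S$. Since $\dim S\leq n-4$, both conditions can
be met. In $\R^n$ this use of Riesz potentials is well known, see e.\,g.\;Harvey
and Lawson \cite{hl}. The passage from stationary varifolds to linear inequalities by
compactness follows White \cite{white}.

\bigskip
Section \ref{sec-smooth} contains the estimates that come from Bochner's
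identity. In section \ref{sec-limit} we transfer them to limit spaces. Theorem
\ref{thmremove} is proved in section \ref{sec-remove}, Theorem \ref{thmhardy} in
section \ref{sec-hardy}, Theorem \ref{thmmain} in section \ref{sec-isop} and
Theorem \ref{thmnonneg} in section \ref{sec-nonneg}. Two local lemmata on
varifolds are deferred to the appendix.

\section{The smoothed problem}\label{sec-smooth}
In this section $p\in N$ is a point with $R(p)\geq100$, and $B_s=B_s(p)$. For
$x\in B_6$ and $s\leq6$, the volume of $B_s(x)$ is comparable to $s^n$ and the
$L^1$ Poincar\'e inequality holds in $B_s(x)$ with constant $Cs$ \cite{buser}.
Moreover, by \cite[Theorem 6.33]{cc96}, there is a smooth function
$\chi\colon N\to[0,1]$ with
\begin{equation}\label{goodcut}
 \chi=1\text{ in }B_s(x),\qquad\supp\chi\subset B_{\frac54s}(x),\qquad
 |\Delta\chi|\leq Cs^{-2}.
\end{equation}

Let $Q\not\equiv0$ be a smooth, symmetric, positive semidefinite $2$-tensor with
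compact support in $B_2$. We put
\begin{equation}\label{defT}
 u=\tr Q,\qquad T=ug-Q,\qquad
 \E(Q)=\int\left(u+\frac{|\dv T|^2}u\right).
\end{equation}
Where $u=0$ we have $\nabla Q=0$, and the integrand is understood to vanish. One
should think of $Q$ as a smoothed version of $\nu\otimes\nu$ times the area
measure of a hypersurface with unit normal $\nu$. Then $\E(Q)$ corresponds to
$\int_\Sigma(1+H^2)$.

Let $F\in H^1_0(B_6)$ solve
\begin{equation}\label{eqF}
 -\Delta F+F=u.
\end{equation}
The function $F$ is smooth and positive in $B_6$. Testing \eqref{eqF} with
$\min(F/\eps,1)$ and letting $\eps\to0^+$, we get
\begin{equation}\label{massF}
 \int_{B_6}F\leq\int u.
\end{equation}

\subsection{Bochner's identity}
\begin{lemma}\label{bochner}
We have
\[
 \int_{B_4}\frac{|\nabla F|^4}{F^3}\leq C\,\E(Q).
\]
\end{lemma}
\begin{proof}
Let $\ell=\log F$, $w=F|\nabla\ell|^2$ and $h=\nabla^2\ell+Q/F$. By \eqref{eqF},
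\begin{equation}\label{eqell}
 \Delta\ell=1-\frac uF-|\nabla\ell|^2,\qquad \tr h=1-|\nabla\ell|^2.
\end{equation}
Bochner's identity for $\ell$, together with
$\Delta\ell+|\nabla\ell|^2=\Delta F/F$, gives
\begin{align*}
 \Delta w&=2F\big(|\nabla^2\ell|^2+\Ric(\nabla\ell,\nabla\ell)\big)
 +2\nabla\ell\cdot\nabla\Delta F-|\nabla\ell|^2\Delta F\\
 &=2F\big(|\nabla^2\ell|^2+\Ric(\nabla\ell,\nabla\ell)\big)
 +w+u|\nabla\ell|^2-2\nabla\ell\cdot\nabla u.
\end{align*}
Since $\Ric\geq-\frac12$, the sum of $w$ and the curvature term is non-negative.
Since $|Q|\leq u$ and $Q=ug-T$,
\[
 F|\nabla^2\ell|^2=F|h|^2-2Q:\nabla^2\ell-\frac{|Q|^2}F
 \geq F|h|^2+2T:\nabla^2\ell-2u\Delta\ell-\frac{u^2}F.
\]
Take $\chi$ from \eqref{goodcut} for the ball $B_4$. As $\chi=1$ near $\supp Q$,
integration by parts and \eqref{eqell} yield
\begin{align*}
 \int w\Delta\chi&\geq2\int\chi F|h|^2
 +\int\Big(4T:\nabla^2\ell-2u\Delta\ell-\frac{2u^2}F+u|\nabla\ell|^2\Big)\\
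 &=2\int\chi F|h|^2+\int\big(-4\dv T\cdot\nabla\ell+3u|\nabla\ell|^2-2u\big)\\
 &\geq2\int\chi F|h|^2-2\E(Q).
\end{align*}
The terms $u^2/F$, which blow up as the smoothing is removed, have cancelled.

In $B_6\setminus\overline{B_2}$ we have $\Delta F=F$. The Cheng--Yau estimate
\cite{cy}, applied to the harmonic function $F(x)\cos t$ on a product with an
interval, gives $|\nabla\ell|\leq C$ in $B_5\setminus B_4$. Hence
$\int w\Delta\chi\leq C\int F$, and by \eqref{massF} we obtain
$\int_{B_4}F|h|^2\leq C\E(Q)$. It remains to note that
$|\nabla\ell|^2\leq1+\sqrt n\,|h|$ by \eqref{eqell}.
\end{proof}

\subsection{Uniform bounds on thin sets}
\begin{lemma}\label{thin}
Let $\sigma$ be either $\rho$ or $\dist(\cdot,p)$. Then
\[
 \int_{\{\sigma<r\}}u\leq Cr^{\frac74}\E(Q)\qquad\text{for all }r>0.
\]
\end{lemma}
\begin{proof}
We may assume $r\leq\frac12$. Let $E=\{\sigma<3r\}\cap B_3$. By \eqref{CN} in the
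first case, and because $n\geq4$ in the second,
\begin{equation}\label{volE}
 \Vol(E\cap B_s(y))\leq Cr^{\frac{15}4}s^{n-\frac{15}4}
 \qquad\text{for }y\in B_4,\quad s\leq3.
\end{equation}
Let $\{x_i\}$ be a maximal $r$-separated subset of $\{\sigma<r\}\cap B_2$. The
balls $B_{2r}(x_i)$ lie in $E$ and have bounded overlap. Testing \eqref{eqF} with
the functions \eqref{goodcut} for the balls $B_r(x_i)$ and summing, we get
\begin{equation}\label{utoF}
 \int_{\{\sigma<r\}}u\leq Cr^{-2}\int_EF.
\end{equation}

Put $\varphi=F^{\frac14}$. By \eqref{massF} and Lemma \ref{bochner},
$\int_{B_4}(\varphi^4+|\nabla\varphi|^4)\leq C\E(Q)$. For $x\in B_3$ and
$s\leq1$, let $\varphi_s(x)$ be the mean of $\varphi$ over $B_s(x)$. The
Poincar\'e and H\"older inequalities give
\[
 |\varphi_s(x)-\varphi_{s/2}(x)|^4\leq Cs^{4-n}\int_{B_s(x)}|\nabla\varphi|^4.
\]
Integrating over $E$, and using Fubini's theorem and \eqref{volE}, we obtain
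\[
 \int_E|\varphi_s-\varphi_{s/2}|^4\leq Cs^{\frac14}r^{\frac{15}4}\E(Q).
\]
Also $\int_E\varphi_1^4\leq C\Vol(E)\,\E(Q)\leq Cr^{\frac{15}4}\E(Q)$. Summing
the $L^4(E)$ norms over $s=2^{-k}$, $k\geq0$, we find
$\int_EF\leq Cr^{\frac{15}4}\E(Q)$. We conclude by \eqref{utoF}.
\end{proof}

\section{Limit spaces}\label{sec-limit}
The class of limit spaces is invariant under rescaling and under change of the
base point. We use the following facts about a limit space $Y=\lim N_j$.
\begin{itemize}
\item[(a)] The set $Y\setminus S$ is a smooth Ricci-flat manifold. It is
exhausted by open sets on which there are smooth embeddings $\Phi_j$ into $N_j$,
compatible with the Gromov--Hausdorff approximations, such that
$\Phi_j^*g_j\to g$ in $C^1_{loc}$. For fixed $\delta,L>0$ and large $j$, the
image of $\Phi_j$ contains $\{\rho\geq\delta\}\cap B_L(p_j)$. See
\cite{anderson} and \cite[Section 7]{cc97}.
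\item[(b)] Volumes of balls converge \cite{colding,cc97}. The ratio
$\Theta(y,r)=r^{-n}\Vol B_r(y)$ is continuous, non-increasing in $r$, and takes
values in $[\theta,\omega_n]$. In particular, $Y$ is proper and doubling.
\item[(c)] If $\Theta(y,\cdot)$ is constant, then $Y$ is a metric cone with
vertex $y$ \cite{cc96,cc97}. In this case $\frac12\dist(\cdot,y)^2$ is smooth on
$Y\setminus S$, with Hessian $g$.
\item[(d)] A sequence of pointed limit spaces, with $\rho$ bounded at the base
points, has a subsequence that converges to a limit space as in (a) and (b). This
follows from Gromov's compactness theorem and a diagonal argument.
\end{itemize}
We fix the exponent
\[
 a=n-\tfrac{13}4,\qquad\text{so that}\qquad a>0,\qquad m-a-2=\tfrac14,\qquad
 a-\tfrac12=n-\tfrac{15}4.
\]
Applying \eqref{CN} in $N_j$ to disjoint balls of radius $\frac r3$, we see that
for $r\leq s$
\begin{equation}\label{packing}
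 \text{an $r$-separated subset of $S\cap B_s(x)$ has at most
 $C(s/r)^{a-\frac12}$ points.}
\end{equation}

By a \emph{cut-off function} we mean a continuous function $Y\to[0,1]$ which is
smooth, with bounded gradient, on $Y\setminus S$. Given two closed sets at
distance at least $r$, there is a cut-off function that equals $1$ near the first
set, vanishes near the second, and has gradient at most $C/r$. Indeed, by
\cite{gw} we can approximate the distance from the first set on $Y\setminus S$ by
a smooth function with gradient at most $2$, with error less than
$\min(\rho,\frac r{10})$. We then compose with a function of one variable.

\begin{lemma}\label{riesz}
For every $\delta\in\,]0,1[$ there is $\eta=\eta(n,\theta,\delta)\in\,]0,1[$ with
the following property. Let $Y$ be a limit space and let $y\in S$ satisfy
$\Theta(y,\eta)-\Theta(y,\eta^{-1})\leq\eta$. Write $d_y=\dist(\cdot,y)$. Then
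there is a smooth function $G$ on $\{\rho>\delta\}\cap B_8(y)$ such that
\[
 \tfrac12d_y^{-a}\leq G\leq2d_y^{-a},\qquad|\nabla G|\leq2a\,d_y^{-a-1},\qquad
 \Delta_PG\leq-\tfrac a8d_y^{-a-2}\quad\text{for every hyperplane }P.
\]
\end{lemma}
\begin{proof}
Suppose that $(Y_j,y_j)$ is a counterexample for $\eta=\frac1j$. By (b)--(d), a
subsequence converges to a limit space which is a cone with vertex $y$. On its
regular part,
\[
 \Delta_P\,d_y^{-a}=-a\,d_y^{-a-2}\big(m-(a+2)|P\nabla d_y|^2\big)
 \leq-\tfrac a4d_y^{-a-2},
\]
where we identify $P$ with the orthogonal projection onto it. Put
$G_j=d_y^{-a}\circ\Phi_j^{-1}$. On $\{\rho\geq\frac\delta2\}\cap B_9(y)$ the
metrics, the Christoffel symbols and the distance functions converge uniformly,
and $d_y\geq\rho\geq\frac\delta2$. Hence $G_j$ has the required properties for
large $j$, a contradiction.
\end{proof}

From now until the end of section \ref{sec-remove}, $\Omega$ is an open subset of
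a limit space $Y$, and $V$ is a stationary varifold of finite mass in
$\Omega\setminus S$. We call a compact set $K\subset S\cap\Omega$
\emph{negligible} if there are cut-off functions $\phi_i$, each equal to $1$ in a
neighbourhood of $K$, with
\[
 \int\big(\phi_i^2+|\nabla\phi_i|^2\big)\dd\mu\to0.
\]
Combining two cut-off functions as $1-(1-\phi)(1-\phi')$, we see that finite
unions of negligible sets are negligible. In the same way,
\begin{equation}\label{union}
 \begin{minipage}{0.8\textwidth}
 if $K'\subset K$ is negligible and all compact subsets of $K\setminus K'$ are
 negligible, then $K$ is negligible.
 \end{minipage}
\end{equation}

\begin{lemma}\label{apriori}
If $\overline{B_{2s}(x)}\subset\Omega$ and $S\cap\overline{B_{2s}(x)}$ is
negligible, then
\[
 \mu\big(\{\rho<r\}\cap B_s(x)\big)\leq C_0\left(\frac rs\right)^{\frac74}
 \mu(B_{2s}(x))\qquad\text{for all }r>0,
\]
where $C_0=C_0(n,\theta)$.
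\end{lemma}
\begin{proof}
By scaling, we may assume $s=1$. Let $f\in C_c^\infty(B_2(x)\setminus S)$, and
let $Q_\eps$ be the tensors given by Lemma \ref{smoothing}. For a fixed small
$\eps$ we transplant $Q_\eps$ to $N_j$ by $\Phi_j$, and form the quantities
\eqref{defT} with the metric of $N_j$. By (a), as $j\to\infty$ the trace changes
by a factor $1+o(1)$, and $\dv T$ changes by
\[
 o(1)\big(|Q_\eps|+|\nabla Q_\eps|\big)=o(1)\sqrt{\tr Q_\eps}.
\]
So the energies converge to $\E(Q_\eps)$. Lemma \ref{thin}, applied at points of
$N_j$ converging to $x$, gives in the limit
$\int_{\{\rho<r\}}\tr Q_\eps\leq Cr^{\frac74}\E(Q_\eps)$. Letting $\eps\to0^+$,
we obtain
\begin{equation}\label{weighted}
 \int_{\{\rho<r\}}f^2\dd\mu\leq Cr^{\frac74}\int\big(f^2+|\nabla f|^2\big)\dd\mu.
\end{equation}
Let $\chi$ be a cut-off function with $\chi=1$ in $B_1(x)$, $\chi=0$ outside
$B_{3/2}(x)$ and $|\nabla\chi|\leq C$. We take $f=\chi(1-\phi_i)$, where the
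$\phi_i$ correspond to $S\cap\overline{B_2(x)}$, and let $i\to\infty$.
\end{proof}

\section{Removability of the singular set}\label{sec-remove}
In view of Lemma \ref{apriori}, Theorem \ref{thmremove} is a consequence of the
following statement.

\begin{prop}\label{capacity}
Every compact subset of $S\cap\Omega$ is negligible.
\end{prop}
\begin{proof}
Let $A$ be the set of those $y\in S\cap\Omega$ for which
$S\cap\overline{B_r(y)}$ is not negligible for any small $r>0$. It is relatively
closed in $\Omega$, and all compact subsets of $(S\cap\Omega)\setminus A$ are
negligible. We suppose that $A\neq\emptyset$ and derive a contradiction.

Let $t\in\,]0,\frac12[$ be a number depending only on $n$ and $\theta$, to be
fixed in Step 3. The constants $c$, $C$ and $K$ below do not depend on $t$. We
put $\delta=t^5$ and take $\eta$ from Lemma \ref{riesz}.

\medskip
\noindent{\it Step 1.} We first find a piece of $A$ along which $Y$ is almost
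conical at all small scales. Let
$\Theta_*=\sup\{\Theta(y,r)\colon y\in A,\ r>0\}$. Choose $y_0\in A$ and $r_0>0$
with $\Theta(y_0,r_0)>\Theta_*-\eta$. By (b), all $y\in A$ close to $y_0$ satisfy
$\Theta_*-\eta<\Theta(y,r)\leq\Theta_*$ for $r\leq r_0$. After rescaling we may
therefore assume that $B_{20}(y_0)\subset\Omega$ and
\begin{equation}\label{pinch}
 \Theta(y,\eta r)-\Theta(y,\eta^{-1}r)\leq\eta\qquad
 \text{for }y\in A\cap B_{20}(y_0),\quad r\leq1.
\end{equation}
We write $d=\dist(\cdot,A)$. Since $d\geq\rho$, we have $d>0$ $\mu$-a.\,e.

\medskip
\noindent{\it Step 2.} We claim that there is $K=K(n,\theta)\geq1$ such that, for
$y\in A\cap B_2(y_0)$ and $r\leq1$,
\begin{equation}\label{local}
 \mu\big(B_r(y)\cap\{Ktr\leq d\leq2Ktr\}\big)\leq
 Ct^{\frac14}\int_{B_{3r}(y)\cap\{d\geq tr\}}\Big(\frac{tr}d\Big)^{\frac94}\dd\mu.
\end{equation}
By scaling we may take $r=1$. Let $\{y_i\}$ be a maximal $t$-separated subset of
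$A\cap B_4(y)$. Every $x\in B_2(y)$ lies within distance $d(x)+t$ of some $y_i$.
By \eqref{pinch}, Lemma \ref{riesz} provides a function $G_i$ for each $y_i$. On
$W=\{\rho>\delta\}\cap B_2(y)$ we define
\[
 U=t^a\sum_iG_i.
\]
Then $\Delta_PU\leq0$ for every $P$. If $x\in W$ and $d(x)\geq t$, we group the
points $y_i$ into dyadic annuli around $x$ and use \eqref{packing} to get
\begin{equation}\label{boundU}
 U\leq C\sum_{k\geq0}\Big(\frac t{2^kd}\Big)^a\Big(\frac{2^kd}t\Big)^{a-\frac12}
 \leq C\Big(\frac td\Big)^{\frac12},\qquad\text{and likewise}\qquad
 |\nabla U|\leq Ct^{\frac12}d^{-\frac32}.
\end{equation}
Put $c_0=\frac143^{-a}$. Where $d\leq2t$, a single term of the sum shows that
$U\geq2c_0$. By \eqref{boundU}, we can choose $K$ so that $U\leq c_0$ where
$d\geq Kt$.

Let $\beta$ be a smooth non-increasing function with $\beta=1$ on $[0,c_0]$ and
$\beta=0$ on $[2c_0,\infty[$. Let $Z=-\beta(U)\nabla U$. This field vanishes
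where $d\leq2t$, and it satisfies $|Z|\leq Ct^{\frac12}d^{-\frac32}$ and
$|Z|\leq C/t$. Furthermore,
\[
 \dv_PZ=-\beta(U)\Delta_PU-\beta'(U)|P\nabla U|^2\geq0\quad\text{in }W.
\]
Where $Kt\leq d\leq2Kt$, the term of the nearest $y_i$ gives
$\dv_PZ\geq ct^{-2}$.

Take a cut-off function $\chi$ with $\chi=1$ in $B_1(y)$, $\chi=0$ outside
$B_{3/2}(y)$ and $|\nabla\chi|\leq C$. Take another one, $\zeta$, which vanishes
near $\{\rho\leq\delta\}$, equals $1$ near $\{\rho\geq2\delta\}$, and satisfies
$|\nabla\zeta|\leq C/\delta$. The field $\chi\zeta Z$ is smooth and compactly
supported in $\Omega\setminus S$, so $\delta V(\chi\zeta Z)=0$. Since
$t^{-2}\leq(t\delta)^{-1}$, this gives
\begin{equation}\label{test}
 t^{-2}\mu\big(B_1(y)\cap\{Kt\leq d\leq2Kt\}\big)\leq
 Ct^{\frac12}\int_{B_2(y)\cap\{d\geq2t\}}d^{-\frac32}\dd\mu
 +\frac C{t\delta}\,\mu(D),
\end{equation}
where $D=B_2(y)\cap\{\rho<2\delta\}\cap\{d\geq2t\}$.

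To estimate $\mu(D)$, let $\{x_l\}$ be a maximal $\frac t2$-separated subset of
$D$. The balls $\overline{B_t(x_l)}$ have bounded overlap and lie in
$B_3(y)\cap\{d\geq t\}$. In particular they do not meet $A$, so Lemma
\ref{apriori} applies to each of them. Recalling that $\delta=t^5$, we obtain
\[
 \frac{\mu(D)}{t\delta}\leq\frac C{t\delta}\Big(\frac\delta t\Big)^{\frac74}
 \mu\big(B_3(y)\cap\{d\geq t\}\big)=Ct\,\mu\big(B_3(y)\cap\{d\geq t\}\big).
\]
As $d\leq3$ in $B_3(y)$, the right-hand side of \eqref{test} is at most
$Ct^{\frac12}\int_{B_3(y)\cap\{d\geq t\}}d^{-\frac94}\dd\mu$. This proves
\eqref{local}.

\medskip
\noindent{\it Step 3.} We now sum \eqref{local} over positions and scales. Assume
that $4Kt\leq1$. For $\eps>0$, put
\[
 \xi=(1-\dist(\cdot,y_0))_+,\qquad w=(d+\eps)^{-2},\qquad
 I_\eps=\int\xi^2w\dd\mu<\infty.
\]
Given $r\leq1$, let $y$ range over a maximal $\frac r2$-separated subset of
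$A\cap B_2(y_0)$. The balls $B_r(y)$ cover $B_1(y_0)\cap\{d\leq2Ktr\}$, and the
balls $B_{3r}(y)$ have bounded overlap. If $x$ belongs to the set on the left of
\eqref{local} and $x'$ to the domain of integration on the right, then
\[
 \xi(x)\leq\xi(x')+4r,\qquad
 w(x)\leq(tr+\eps)^{-2}\leq w(x')\Big(\frac{d(x')}{tr}\Big)^2,\qquad
 r^2w(x')\leq t^{-2}.
\]
Hence \eqref{local} implies
\[
 \int_{\{Ktr\leq d\leq2Ktr\}}\xi^2w\dd\mu\leq
 Ct^{\frac14}\int_{\{d\geq tr\}}\big(\xi^2w+t^{-2}\big)
 \Big(\frac{tr}d\Big)^{\frac14}\dd\mu.
\]
We sum over $r=2^{-k}$, $k\geq0$. On the right, the factors $(tr/d)^{\frac14}$
with $tr\leq d$ have a bounded sum. On the left, the domains cover
$\{0<d\leq2Kt\}$, while $w\leq t^{-2}$ where $d>2Kt$. Therefore
\[
 I_\eps\leq Ct^{\frac14}I_\eps+Ct^{-2}\mu(\Omega).
\]
We fix $t$ so that also $Ct^{\frac14}\leq\frac12$. Letting $\eps\to0^+$, we
conclude that
\begin{equation}\label{finite}
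 \int_{B_{1/2}(y_0)}d^{-2}\dd\mu<\infty.
\end{equation}

\medskip
\noindent{\it Step 4.} Let $A'=A\cap\overline{B_{1/4}(y_0)}$. For $s<\frac14$,
take a cut-off function $\phi$ which equals $1$ near $A'$, vanishes outside the
$s$-neighbourhood of $A'$, and satisfies $|\nabla\phi|\leq C/s$. By
\eqref{finite},
\[
 \int\big(\phi^2+|\nabla\phi|^2\big)\dd\mu\leq
 C\int_{B_{1/2}(y_0)\cap\{d\leq s\}}d^{-2}\dd\mu\to0\qquad\text{as }s\to0^+.
\]
So $A'$ is negligible. By \eqref{union}, so is $S\cap\overline{B_{1/4}(y_0)}$.
This contradicts $y_0\in A$.
\end{proof}

\section{The Hardy inequality}\label{sec-hardy}
We return to smooth manifolds. Theorem \ref{thmremove} has the following
consequence at a single scale.

\begin{lemma}\label{onescale}
For every $t\in\,]0,\frac12[$ there is $\Lambda=\Lambda(n,\theta,t)\geq100$ with
the following property. If $p\in N$ satisfies $R(p)\geq\Lambda$ and
$\rho(p)\leq1$, then every varifold in $N$ satisfies
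\[
 \mu\big(\{t\leq\rho\leq2t\}\cap B_1(p)\big)\leq4C_0t^{\frac74}\mu(B_8(p))
 +\Lambda\,\|\delta V\|\big(\{\rho>\Lambda^{-1}\}\cap B_8(p)\big).
\]
\end{lemma}
\begin{proof}
Suppose that $(N_j,p_j,V_j)$ is a counterexample for $\Lambda=j$. We normalize
$\mu_j(B_8(p_j))=1$. Then
\[
 \mu_j\big(\{t\leq\rho\leq2t\}\cap B_1(p_j)\big)\geq4C_0t^{\frac74},\qquad
 \|\delta V_j\|\big(\{\rho>\tfrac1j\}\cap B_8(p_j)\big)\leq\tfrac1j.
\]
A subsequence of $(N_j,p_j)$ converges to a limit space $(Y,p)$. We pull the
measures $V_j$ back by $\Phi_j$. A further subsequence converges weakly to a
varifold $V$ in $B_8(p)\setminus S$ of mass at most $1$. For a fixed test field
$X$, the function $\dv_PX$ computed with $\Phi_j^*g_j$ converges uniformly to the
one computed with $g$, by (a). Hence $V$ is stationary.

The set $\{t\leq\rho\leq2t\}\cap\overline{B_1(p)}$ is compact in $Y\setminus S$,
so its $\mu$-measure is at least $4C_0t^{\frac74}$. On the other hand, Theorem
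\ref{thmremove}, rescaled by the factor $2$, gives
\[
 \mu\big(\{\rho<3t\}\cap B_2(p)\big)\leq C_0\big(\tfrac32t\big)^{\frac74}
 <4C_0t^{\frac74}.
\]
This is a contradiction.
\end{proof}

\medskip
\noindent{\it Proof of Theorem \ref{thmhardy}.} We may assume that $\rho$ is
finite. The integral $J=\int\rho^{-1}\dd\mu$ is finite, because $V$ has compact
support. Let $t$ and $\Lambda$ be as in Lemma \ref{onescale}. For $r=2^k$,
$k\in\mathbb Z$, put
\[
 E_r=\{tr\leq\rho\leq2tr\}\cap\{R\geq\Lambda r\}.
\]
Let $p$ range over a maximal $r$-separated subset of $E_r$. The balls $B_{8r}(p)$
have bounded overlap and lie in $\{\rho<9r\}$. Applying Lemma \ref{onescale} at
scale $r$ and summing, we obtain
\[
 \int_{E_r}\frac{\dd\mu}\rho\leq\frac{\mu(E_r)}{tr}\leq
 Ct^{\frac34}\,\frac{\mu(\{\rho<9r\})}r
 +\frac{C\Lambda}t\,\|\delta V\|\big(\{\Lambda^{-1}r<\rho<9r\}\big).
\]
We sum over $k$. The first terms on the right add up to at most $Ct^{\frac34}J$.
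Each point of $N$ belongs to at most $C\log\Lambda$ of the sets in the second
terms. Finally, a point that lies in no $E_r$ satisfies $R<\Lambda\rho/t$. Thus
\[
 J\leq Ct^{\frac34}J+\frac{C\Lambda\log\Lambda}t\,\|\delta V\|(N)
 +\frac\Lambda t\int_N\frac{\dd\mu}R.
\]
We conclude by choosing $t=t(n,\theta)$ with $Ct^{\frac34}\leq\frac12$. \qed

\section{The isoperimetric inequality}\label{sec-isop}
We deduce Theorem \ref{thmmain} from Theorem \ref{thmhardy} by the covering
argument of \cite{allard,ms}.

\medskip
\noindent{\it Step 1.} Let $V\neq0$ be as in the theorem, with
$\|\delta V\|(N)<\infty$, and let $\tau=\|\delta V\|+\rho^{-1}\mu$. Let $C_1$ be
the constant of Lemma \ref{monotone}, and define $r>0$ by
$C_1\tau(N)r^{1-m}=\frac13\omega_m$. For $\mu$-a.\,e.\;$x$, the number
\[
 D(x)=\sup_{s>0}s^{-m}\mu(B_s(x))
\]
is finite and at least $\omega_m$. For such $x$, Lemma \ref{monotone} gives
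\[
 D(x)\leq C_1\int_0^rt^{-m}\tau(B_t(x))\dd t+\tfrac13D(x).
\]
Hence there is $t\in\,]0,r]$ with
$C_1r\,t^{-m}\tau(B_t(x))\geq\frac12D(x)$. For this $t$,
\[
 \mu(B_{5t}(x))\leq(5t)^mD(x)\leq Cr\,\tau(B_t(x)).
\]
The Vitali covering lemma yields
$\mu(N)\leq Cr\,\tau(N)\leq C\tau(N)^{\frac m{m-1}}$. Together with Theorem
\ref{thmhardy}, this proves \eqref{isop}.

\medskip
\noindent{\it Step 2.} Let $f\in C_c^\infty(\Sigma)$. By Sard's theorem, for
a.\,e.\;$t>0$ the set $\Sigma_t=\{|f|\geq t\}$ is a compact manifold with
corners. Its image in $N$, counted with multiplicity, is a rectifiable varifold
$V_t$ with density at least $1$. The divergence theorem gives
\[
 \|\delta V_t\|(N)\leq\int_{\Sigma_t}|H|+\mathcal H^{m-1}(\{|f|=t\})
 +\mathcal H^{m-1}(\partial\Sigma\cap\Sigma_t).
\]
By Minkowski's integral inequality, the left-hand side of \eqref{sob} is at most
$\int_0^\infty\mathcal H^m(\Sigma_t)^{\frac{m-1}m}\dd t$. So \eqref{sob} follows
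from \eqref{isop} and the coarea formula. In the Ricci-flat case, the
Bishop--Gromov inequality shows that $R\equiv\infty$. \qed

\section{Non-negative Ricci curvature}\label{sec-nonneg}
Here we prove Theorem \ref{thmnonneg}, and constants may depend on $N$. We choose
$\theta$ smaller than $\lim_{r\to\infty}r^{-n}\Vol B_r(o)$ and write
$d=\dist(\cdot,o)$. Since $\Ric\geq0$, the scalar curvature bounds $|\Ric|$, and
so $R\geq c(1+d)$. By \eqref{isop} and Step 2 of section \ref{sec-isop}, it
suffices to prove that
\begin{equation}\label{goal}
 J(V):=\int_N\frac{\dd\mu}{1+d}\leq C\|\delta V\|(N)
\end{equation}
for all compactly supported varifolds. We may assume that $\rho$ is finite, as
otherwise $R\equiv\infty$ and Theorem \ref{thmmain} applies.

\medskip
\noindent{\it Step 1.} We prove \eqref{goal} up to a compactly supported term.
Let $b^{2-n}$ be the Green function with pole $o$, normalized so that $b/d\to1$
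at infinity. Then $|\nabla b|\leq C$, and by \cite[Section 2]{cm} the mean of
\[
 \big||\nabla b|^2-1\big|^2+|\nabla^2b^2-2g|^2
\]
over $B_r(o)$ tends to $0$ as $r\to\infty$. Fix $\delta>0$. Around points of
$\{\rho\geq\delta d\}$, Schauder estimates in harmonic coordinates show that
$|\nabla b|^2$ and $\nabla^2b^2$ are uniformly H\"older continuous at the scale
$\delta d$. So on this set the two quantities tend to $1$ and $2g$ uniformly as
$d\to\infty$. Since $m-1\geq2$, we get
\begin{equation}\label{hessb}
 \Delta_Pb=\frac{\frac12\Delta_Pb^2-|P\nabla b|^2}b\geq\frac1d
 \qquad\text{on }\{\rho\geq\delta d\},\text{ outside a compact set.}
\end{equation}

Let $\tilde\rho$ be a smooth function with $|\tilde\rho-\rho|\leq\frac12\rho$ and
$|\nabla\tilde\rho|\leq2$ \cite{gw}. Given $\eps\in\,]0,1[$, take a smooth
function $\gamma\colon\R\to[0,1]$ with $|\gamma'|\leq\eps$, which equals $1$ on
$[\log\eps,\infty[$ and vanishes near $-\infty$. Let $X$ be a smooth vector field
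that vanishes near $o$, equals $\zeta\nabla b$ outside $B_1(o)$, where
$\zeta=\gamma(\log(\tilde\rho/b))$, and satisfies $|X|\leq C$.

Outside $B_1(o)$ we have $|\nabla\zeta|\leq C\eps(\rho^{-1}+d^{-1})$. There, too,
$d^{-1}\leq C\eps\rho^{-1}$ where $\zeta<1$, and $\rho\geq\delta(\eps)d$ where
$\zeta>0$. By \eqref{hessb}, there is $r_0=r_0(\eps)\geq1$ such that
\[
 \dv_PX\geq\frac1d-C\eps\Big(\frac1\rho+\frac1d\Big)
 \qquad\text{outside }B_{r_0}(o),
\]
with $C$ independent of $\eps$. Theorem \ref{thmhardy} gives
$\int\rho^{-1}\dd\mu\leq C\|\delta V\|(N)+CJ(V)$. We integrate $\dv_PX$ with
respect to $V$ and fix $\eps$ small, obtaining
\begin{equation}\label{almost}
 J(V)\leq C\|\delta V\|(N)+C\mu(B_{r_0}(o)).
\end{equation}

\medskip
\noindent{\it Step 2.} If \eqref{goal} fails, there are compactly supported
varifolds $V_j$ with $J(V_j)=1$ and $\|\delta V_j\|(N)\to0$. A subsequence
converges to a stationary varifold $V$ in $N$ with $J(V)\leq1$, so that
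$\mu(B_r(o))\leq1+r$ for all $r$. By \eqref{almost}, $\mu(B_{2r_0}(o))>0$.

For $\sigma=\dist(\cdot,p)$, the proofs in section \ref{sec-smooth} use only the
lower bounds on Ricci curvature and volume. Hence Lemma \ref{thin} applies to
$(N,r^{-2}g,o)$ for every $r$. Combining it with Lemma \ref{smoothing}, as in the
derivation of \eqref{weighted}, we get for $r\geq2r_0$
\[
 \mu(B_{2r_0}(o))\leq C\Big(\frac{r_0}r\Big)^{\frac74}\mu(B_{2r}(o))
 \leq C\Big(\frac{r_0}r\Big)^{\frac74}(1+2r).
\]
The right-hand side tends to $0$ as $r\to\infty$, a contradiction. \qed

\section*{Appendix: Technical lemmata}
\begin{applemma}\label{smoothing}
Let $V$ be a stationary varifold in a smooth, possibly incomplete, Riemannian
$n$-manifold, and let $f$ be a smooth function with compact support. For small
$\eps>0$ there are smooth, symmetric, positive semidefinite $2$-tensors $Q_\eps$,
supported in the $\eps$-neighbourhood of $\supp f$, such that
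\begin{itemize}
\item $(\tr Q_\eps)\Vol\rightharpoonup f^2\mu$ as $\eps\to0^+$,
\item $|\nabla Q_\eps|^2\leq C_\eps\tr Q_\eps$ for some constant $C_\eps$,
\item $\limsup_{\eps\to0^+}\E(Q_\eps)\leq\int(f^2+4|\nabla f|^2)\dd\mu$.
\end{itemize}
\end{applemma}
\begin{proof}
In this proof, constants may depend on the metric near $\supp f$. Let
$k(x,y)=\eps^{-n}\kappa(\dist(x,y)/\eps)^2$, where $\kappa$ is smooth, constant
near $0$, supported in $[0,1[$, and $\int_{\R^n}\kappa(|z|)^2\dd z=1$. Let
$\Pi=\Pi(x,y)$ be the parallel transport from $y$ to a nearby point $x$ along the
shortest geodesic. With $\nu$ a unit normal to $P$, define
\[
 Q_\eps(x)=\int k(x,y)\,\Pi\nu\otimes\Pi\nu\,f(y)^2\dd V(y,P),
\]
and let $u_\eps$ and $T_\eps$ be given by \eqref{defT}. The first item holds
because $\int k(x,y)\dd x\to1$ uniformly for $y\in\supp f$. The second follows
from $k+|\nabla_xk|\leq C_\eps\sqrt k$ and the Cauchy--Schwarz inequality.

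Given a smooth vector field $X$, put $X_\eps(y)=\int k(x,y)\Pi^{-1}X(x)\dd x$.
Let $e$ be a unit vector at $y$. The first variation formula for the distance
shows that $\nabla_xk\cdot\Pi e=-\nabla_yk\cdot e$. The covariant derivatives of
$\Pi$ in both variables vanish on the diagonal, so they are $O(\eps)$ on
$\supp k$. We integrate by parts in the first of the two expressions
\[
 \int k\,\nabla_{\Pi e}X\cdot\Pi e\dd x\qquad\text{and}\qquad
 \nabla_eX_\eps\cdot e,
\]
and differentiate under the integral in the second. Each of them is then seen to
differ from $\int(\nabla_yk\cdot e)\,X\cdot\Pi e\dd x$ by at most
$C\eps\int k|X|\dd x$. Summing over an orthonormal basis of $P$ and integrating
against $f^2V$, we get
\[
 \left|\int T_\eps:\nabla X-\int f^2\dv_PX_\eps\dd V\right|
 \leq C\eps\iint k\,|X(x)|\,f(y)^2\dd x\dd\mu(y).
\]
Since $\delta V(f^2X_\eps)=0$, the second integral on the left is at most
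$2\int|f||\nabla f||X_\eps|\dd\mu$ in absolute value. As $X$ is arbitrary,
\[
 |\dv T_\eps|(x)\leq\int k(x,\cdot)\,|f|\big(2|\nabla f|+C\eps|f|\big)\dd\mu.
\]
By the Cauchy--Schwarz inequality,
$|\dv T_\eps|^2\leq u_\eps\int k\,(2|\nabla f|+C\eps|f|)^2\dd\mu$, and the third
item follows.
\end{proof}

\begin{applemma}\label{monotone}
Let $V$ be a varifold in $N$ with locally bounded first variation, and let
$\tau=\|\delta V\|+\rho^{-1}\mu$. There is $C_1=C_1(n)$ such that
\[
 s^{-m}\mu(B_s(x))\leq C_1\int_s^\infty t^{-m}\tau(B_t(x))\dd t
 \qquad\text{for all }x\in N,\quad s>0,
\]
provided that $\mu(N)<\infty$.
\end{applemma}
\begin{proof}
Suppose first that $\rho_0=\rho(x)$ is finite. After an affine change, the
coordinates $z$ of Definition \ref{defscales} on $B_{\rho_0/2}(x)$ satisfy
$z(x)=0$, $|g_{ij}-\delta_{ij}|\leq C|z|/\rho_0$ and
$|\Gamma_{ij}^k|\leq C/\rho_0$ for $|z|\leq c\rho_0$. For a small $c=c(n)$ and
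$t\leq t_0=c\rho_0$, we have
\[
 B_{t/8}(x)\subset\{|z|\leq\tfrac t4\},\qquad\{|z|\leq\tfrac t2\}\subset B_t(x).
\]

If $s\geq t_0/8$, then $\rho\leq Cs$ in $B_s(x)$. Hence
$\mu(B_s(x))\leq Cs\,\tau(B_s(x))$, and the assertion follows by integrating over
$t\in[s,2s]$ only.

For smaller $s$, take a smooth non-increasing function $\phi$ with $\phi=1$ on
$[0,\frac14]$ and $\phi=0$ on $[\frac12,\infty[$. For $t\leq t_0$, the field
$X=\phi(|z|/t)\,z^i\partial_i$ satisfies $|X|\leq Ct$ and
\[
 \dv_PX\geq m\phi\Big(\frac{|z|}t\Big)+\frac{|z|}t\phi'\Big(\frac{|z|}t\Big)
 -\frac{Ct}{\rho_0}\qquad\text{in }B_t(x).
\]
Put $I(t)=\int\phi(|z|/t)\dd\mu$. Since $\rho\leq2\rho_0$ in $B_t(x)$, we obtain
$mI-tI'\leq Ct\,\tau(B_t(x))$, that is,
\[
 -\frac{\mathrm d}{\mathrm dt}\big(t^{-m}I\big)\leq Ct^{-m}\tau(B_t(x)).
\]
We integrate from $8s$ to $t_0$, and use $I(8s)\geq\mu(B_s(x))$,
$I(t_0)\leq\mu(B_{t_0}(x))$ and the case $s=t_0$ treated above.

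If $\rho\equiv\infty$, the differential inequality holds with $\rho_0$
arbitrarily large and $\tau$ replaced by $\|\delta V\|+\rho_0^{-1}\mu$. The
additional terms, including $t_0^{-m}\mu(N)$, tend to $0$ as $\rho_0\to\infty$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{allard} W.\,K. Allard. On the first variation of a varifold.
\emph{Ann. of Math.} 95 (1972), 417--491.
\bibitem{anderson} M.\,T. Anderson. Convergence and rigidity of manifolds under
Ricci curvature bounds. \emph{Invent. Math.} 102 (1990), 429--445.
\bibitem{bfm} L. Benatti, M. Fogagnolo, L. Mazzieri. Minkowski inequality on
complete Riemannian manifolds with nonnegative Ricci curvature.
\emph{Anal. PDE} 17 (2024).
\bibitem{brendle} S. Brendle. Sobolev inequalities in manifolds with nonnegative
curvature. \emph{Comm. Pure Appl. Math.} 76 (2023), 2192--2218.
\bibitem{buser} P. Buser. A note on the isoperimetric constant.
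\emph{Ann. Sci. \'Ecole Norm. Sup.} 15 (1982), 213--230.
\bibitem{cc96} J. Cheeger, T.\,H. Colding. Lower bounds on Ricci curvature and
the almost rigidity of warped products. \emph{Ann. of Math.} 144 (1996),
189--237.
\bibitem{cc97} J. Cheeger, T.\,H. Colding. On the structure of spaces with Ricci
curvature bounded below. I. \emph{J. Differential Geom.} 46 (1997), 406--480.
\bibitem{cn} J. Cheeger, A. Naber. Regularity of Einstein manifolds and the
codimension 4 conjecture. \emph{Ann. of Math.} 182 (2015), 1093--1165.
\bibitem{cy} S.\,Y. Cheng, S.-T. Yau. Differential equations on Riemannian
manifolds and their geometric applications. \emph{Comm. Pure Appl. Math.} 28
(1975), 333--354.
\bibitem{cw} H.\,I. Choi, A.-N. Wang. A first eigenvalue estimate for minimal
hypersurfaces. \emph{J. Differential Geom.} 18 (1983), 559--562.
\bibitem{colding} T.\,H. Colding. Ricci curvature and volume convergence.
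\emph{Ann. of Math.} 145 (1997), 477--501.
\bibitem{cm} T.\,H. Colding, W.\,P. Minicozzi II. Harmonic functions with
polynomial growth. \emph{J. Differential Geom.} 46 (1997), 1--77.
\bibitem{deng} Q. Deng. An $L^2$ Michael--Simon inequality in manifolds with
nonnegative Ricci curvature. arXiv:2612.02235.
\bibitem{ding} Q. Ding. Poincar\'e inequality on minimal graphs over manifolds
and applications. arXiv:2111.04458.
\bibitem{eh} T. Eguchi, A.\,J. Hanson. Asymptotically flat self-dual solutions to
Euclidean gravity. \emph{Phys. Lett. B} 74 (1978), 249--251.
\bibitem{glm} L. Giacomelli, M. {\L}asica, S. Moll. Regular $1$-harmonic flow.
\emph{Calc. Var. Partial Differential Equations} 58 (2019).
\bibitem{gw} R.\,E. Greene, H. Wu. $C^\infty$ approximations of convex,
subharmonic, and plurisubharmonic functions.
\emph{Ann. Sci. \'Ecole Norm. Sup.} 12 (1979), 47--84.
\bibitem{hl} F.\,R. Harvey, H.\,B. Lawson. Removable singularities for nonlinear
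subequations. \emph{Indiana Univ. Math. J.} 63 (2014), 1525--1552.
\bibitem{hs} D. Hoffman, J. Spruck. Sobolev and isoperimetric inequalities for
Riemannian submanifolds. \emph{Comm. Pure Appl. Math.} 27 (1974), 715--727.
\bibitem{irv} D. Impera, M. Rimoldi, G. Veronelli. Sobolev and Michael--Simon
inequalities via the ABP method beyond Euclidean volume growth.
arXiv:2606.17697.
\bibitem{klr} K.-K. Kwong, J. Lee, F. Ricci. Jacobian estimates and geometric
inequalities under intermediate Ricci curvature. arXiv:2609.13690.
\bibitem{mawu} H. Ma, J. Wu. Sobolev inequalities in manifolds with nonnegative
intermediate Ricci curvature. arXiv:2303.09285.
\bibitem{ms} J.\,H. Michael, L.\,M. Simon. Sobolev and mean-value inequalities on
generalized submanifolds of $\R^n$. \emph{Comm. Pure Appl. Math.} 26 (1973),
361--379.
\bibitem{white} B. White. Which ambient spaces admit isoperimetric inequalities
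for submanifolds? \emph{J. Differential Geom.} 83 (2009), 213--228.
\end{thebibliography}
\end{document}
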